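\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\qf}[1]{\langle #1\rangle}

\begin{document}

\title[Irrationality of moduli of spin bundles]
{Irrationality of moduli spaces of spin bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for odd $n\ge31$, the moduli space of
$\Spin(n)$-bundles on a very general complex curve of large genus is
not stably rational, and that all its unirational parametrizations
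have even degree. Thus the rationality problem for moduli of
principal bundles has a negative answer even for simple simply
connected groups. The obstruction comes from a flow of quadratic
forms along the dual graph of a degenerate curve.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Explicit coordinates for vector bundles on a curve of genus $g$ go
back to Tyurin \cite{Ty}: a generic framed bundle of rank $n$ and
degree $ng$ is determined by $ng$ points of the curve, each equipped
with a direction in $\C^n$. Krichever \cite{Kr} built on these
coordinates his theory of Lax equations on curves. Krichever and
Sheinman \cite{KSh} found the orthogonal and symplectic counterparts
of the Lax operators, and parametrizations of Tyurin type for
semisimple groups $G$ were studied further in \cite{Wo,Sh}.

Behind these constructions lies the question whether a generic
$G$-bundle can be specified, in exactly one way, by independent
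parameters. In other words, is the moduli space $M_G$ of semistable
$G$-bundles rational? A variety $M$ is {\it stably rational} if some
$M\times\PP^k$ is rational, and {\it retract rational} if some
dominant rational map $\PP^k\dashrightarrow M$ has a rational section.
Rationality implies the first property, and the first implies the
second.

For simple simply connected $G$, the variety $M_G$ is unirational
\cite{KNR}. The moduli spaces of vector bundles of coprime rank and
degree with fixed determinant are rational \cite{KS}, and so are
certain moduli spaces of twisted symplectic bundles \cite{BH1}.
Obstructions have been sought in the unramified Brauer group, but it
vanishes for $\mathrm{SL}(n)$ and $\mathrm{PGL}(n)$ \cite{BHH1,BHH2}.
To our knowledge, no simply connected group with irrational $M_G$ was
known.

Here we show that such groups exist. {\it For every odd $n\ge31$ and
every sufficiently large $g$, the variety $M_{\Spin(n)}$ of a very
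general curve of genus $g$ is not retract rational.} A stronger
statement is given in Theorem~\ref{T:main}. The bound on $g$ is
effective but very large. The cases of $\mathrm{SL}(n)$,
$\mathrm{Sp}(2n)$ and the even spin groups are not settled by our
argument.

The general strategy is to degenerate the variety and to use an
unramified symbol in Galois cohomology. It comes from
\cite{CTO,Vo,CTP,Sch}; for the specialization of rational curves see
\cite{Ko}. The new point is the source of the symbol. A spin bundle on
a degenerating curve defines a flow of quadratic forms along the dual
graph. On a suitable graph, a conservation law for dimensions prevents
these forms from ramifying. That law is an identity between integers,
and we arrange that cohomology of bounded degree cannot detect its
failure by a high power of $2$. This is why the symbol does not vanish.

In Section~\ref{S:webs} we introduce a class of labelled graphs and
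attach to each of them a variety with an action of an elementary
abelian $2$-group.

In Section~\ref{S:symbol} we construct the graph and the non-zero
symbol. The recursion used there is a topological version of the
construction of designs for the pigeonhole principle by Beame and Riis
\cite{BR}. The use of Milnor operations follows Tezuka and Yagita
\cite{TY}.

In Section~\ref{S:witt} we study flows of quadratic forms and define
the flow of a bundle.

In Section~\ref{S:irr} we find two points of the moduli space which
cannot be joined by a rational curve over their field of definition,
and deduce the main theorem.

\section{Webs and their varieties}\label{S:webs}

\subsection{Blocks}

Fix an odd $n\ge31$. Consider a partition $n=n_1+\dots+n_b$ into odd
parts, with $n_1=1$ and $n_i\ge3$ for $i>1$. The indices
$1,\dots,b$ are called {\it blocks}. A set $I$ of blocks is called a
{\it word}, and its {\it size} is $|I|=\sum_{i\in I}n_i$. We identify
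a word with its indicator vector in $\Z^b$. A {\it triple} consists of
three pairwise disjoint non-empty words of the same size.

\begin{lemma}\label{L:blocks}
The partition can be chosen so that the differences $I-I'$, where $I$
and $I'$ belong to a common triple, span the hyperplane
$\sum n_ix_i=0$ in $\Q^b$.
\end{lemma}

\begin{proof}
Let $h$ be a linear function on $\Q^b$ which is constant on every
triple and vanishes on the first block. We have to show that $h=0$.
We denote blocks by their sizes. Note that any three blocks of the
same size form a triple.

For $n=31$ take the blocks $1,3,3',5,5',7,7'$. The triples
\[
 (1+7,\ 3+5,\ 3'+5'),\quad (1+7,\ 3+5',\ 3'+5),\quad (7,\ 7',\ 1+3+3')
\]
give $h(3)=h(3')=h(5)=h(5')$ and $h(7)=h(7')=2h(3)$. The triple
$(5+5',\,3+7,\,3'+7')$ then gives $h=0$.

For $n=33$ take $1,3,3,3,3,5,5,5,5$, and for $n=35$ take
$1,3,3,3,3,5,5,5,7$. The triple $(1+5,\,3+3,\,3+3)$ gives
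$h(5)=2h(3)$. The words $5+5$ and $1+3+3+3$ are completed to a triple
by $5+5$ in the first case and by $3+7$ in the second. Hence
$2h(5)=3h(3)$, and $h=0$.

To pass from $n$ to $n+6$, add two blocks of size $3$.
\end{proof}

We fix such a partition and put $r=n-b$.

\subsection{Webs}

The following graphs are a variant of those of \cite{MOY}. A {\it web}
is a finite oriented graph without loops in which every edge $e$ has a
label $|e|\in\{1,\dots,n\}$, and every vertex is of one of five kinds:
\begin{itemize}
\item a {\it trivalent vertex}, where edges labelled $i$ and $j$ merge
into an edge labelled $i+j$, or an edge labelled $i+j$ splits into
such edges;
\item a {\it passage}, with one incoming and one outgoing edge of the
same label;
\item a {\it source}, with two outgoing edges labelled $1$;
\item a {\it sink}, with one incoming edge labelled $n$;
\item an {\it end}, with a single edge; it is an {\it input} if the
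edge leaves it, and an {\it output} otherwise.
\end{itemize}
An output can be glued to an input of the same label, producing a
passage. A web without ends is {\it closed}.

A {\it marking} assigns to every end a word whose size is the label of
its edge. A {\it colouring} of a marked web assigns to every edge $e$
a word of size $|e|$. It must agree with the marking at the ends, be
unchanged at passages, and be given by disjoint union at trivalent
vertices.

\begin{lemma}\label{L:router}
Let $(I,I',I'')$ be a triple and $\ell\ge1$. There is a web with
$\ell$ inputs and $\ell$ outputs, all labelled $|I|$, with the
following property. It has a colouring for every marking by $I$ and
$I'$ in which $I$ occurs equally often among the inputs and among the
outputs.
\end{lemma}

\begin{proof}
Call a {\it gate} two wires of label $|I|$ which merge and then split
again. Two disjoint words entering a gate may stay on their wires or
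be exchanged.

Take two wires and an auxiliary closed wire. Let the latter pass
through three gates, shared with the first wire, the second wire and
again the first wire. Give it the colour $I''$ before the first gate.
If no exchange is made, any two words from $\{I,I'\}$ pass unchanged.
If the two words are different, we may make all three exchanges. The
words are then transposed, and $I''$ returns to the auxiliary wire.

It remains to arrange such switches along a sequence of transpositions
which contains every permutation of $\ell$ wires as a subproduct.
\end{proof}

\subsection{The variety of a web}\label{SS:variety}

Let $G=\Spin(n)$ be the spin group of the standard form on $\C^n$.
Split the coordinates according to the partition,
$\C^n=R_1\oplus\dots\oplus R_b$, and put $R_I=\bigoplus_{i\in I}R_i$.
Let $V\cong(\Z/2)^r$ be the group of diagonal matrices with entries
$\pm1$ which have determinant $1$ on every $R_i$. The group $\SO(n)$,
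and hence $V$, acts on $G$ by conjugation.

For a non-degenerate subspace $R\ne0$, exactly one of $R$, $R^\perp$
has even dimension. Let $\iota_R\in\SO(n)$ act as $-1$ on that one and
as $1$ on the other. A {\it lift of $R$} is an element of $G$ over
$\iota_R$; for $R=\C^n$ we allow only the lift $1$. If $R\ne\C^n$, the
lifts are multiples of the Clifford product of an orthogonal basis of
the $(-1)$-eigenspace of $\iota_R$. Therefore every lift $m$ of $R$
satisfies
\begin{equation}\label{E:sign}
 \sigma m\sigma^{-1}=\det(\sigma|_R)\,m
 \qquad\text{for }\sigma\in\SO(n),\ \sigma R=R.
\end{equation}
In particular, the lifts of all subspaces of a given dimension form
one conjugacy class, closed under inversion, and the lifts of $R_I$
are fixed by $V$. Choose a lift $m_I$ of every $R_I$.

Let $\Omega$ be a marked web, with the edges at each vertex ordered in
some way. For an end $v$ marked $I$, put $X_v=\{m_I\}$ if $v$ is an
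input and $X_v=\{m_I^{-1}\}$ if it is an output. For any other vertex
let $X_v$ be the set of tuples $(m_{v,e})_{e\ni v}$ of lifts of
subspaces $R_{v,e}$ of dimension $|e|$ such that
\begin{equation}\label{E:vertex}
 \prod_{e\ni v}m_{v,e}=1.
\end{equation}
At a trivalent vertex we also require the largest subspace to be the
orthogonal sum of the other two. Let $Y(\Omega)$ be the variety of
collections consisting of a point of every $X_v$ and an element
$\gamma_e\in G$ for every edge $e\colon v\to v'$, subject to
\begin{equation}\label{E:edge}
 \gamma_e\,m_{v,e}\,\gamma_e^{-1}=m_{v',e}^{-1}.
\end{equation}
The group $V$ acts on $Y(\Omega)$ by simultaneous conjugation. If
$\Omega$ is glued from marked webs $\Omega_i$ along equally marked
ends, there is an obvious equivariant map
\begin{equation}\label{E:glue}
 \prod_iY(\Omega_i)\longrightarrow Y(\Omega).
\end{equation}

\begin{lemma}\label{L:Y}
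The variety $Y(\Omega)$ is non-empty, smooth and connected. If
$\Omega$ has a colouring, then $V$ has a fixed point on $Y(\Omega)$.
\end{lemma}

\begin{proof}
For a vertex which is not an end, $X_v$ is a single $G$-orbit. Indeed,
$\SO(n)$ is transitive on orthogonal decompositions with given
dimensions. By \eqref{E:sign}, products of two reflections in vectors
from different summands realize all changes of lifts compatible with
\eqref{E:vertex}. The projection $Y(\Omega)\to\prod X_v$ is smooth and
surjective, and its fibres are products of cosets of centralizers of
semisimple elements. These centralizers are connected because $G$ is
simply connected \cite{St}. This proves the first statement.

Given a colouring, choose at every vertex a point of $X_v$ formed by
lifts of the subspaces $R_I$. It is fixed by $V$. For an edge of
colour $I$ we have $m_{v',e}^{-1}=\pm m_{v,e}$. If the sign is plus,
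take $\gamma_e=1$. Otherwise $|I|<n$, and we take
$\gamma_e=m_{\{i,j\}}$ with $i\in I$, $j\notin I$. This element is
fixed by $V$. It acts on $R_I$ with determinant $(-1)^{n_i}=-1$, so
\eqref{E:edge} holds.
\end{proof}

\section{Non-vanishing of a symbol}\label{S:symbol}

\subsection{Split spaces}

All chains and cohomology groups have coefficients in $\F_2$. Let
$B_\bullet$ be the homogeneous bar resolution of $V$, so that $B_i$ is
a free $\F_2[V]$-module with $\F_2$-basis $V^{i+1}$. Let
$\Delta\colon B_\bullet\to B_\bullet\otimes B_\bullet$ be the
Alexander--Whitney diagonal. We call a $V$-space $Y$ {\it $d$-split}
if there is an equivariant chain map
\[
 \theta\colon B_{\le d}\longrightarrow C_\bullet(Y)
\]
to the singular chains which preserves the augmentation.

A non-empty space is $0$-split, and a space with a fixed point is
$d$-split for all $d$. The target of an equivariant map from a
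$d$-split space is $d$-split. A product of $d$-split spaces is
$d$-split, by means of $\Delta$ and the cross product. Finally, for a
$d$-split space,
\begin{equation}\label{E:inj}
 H^i(V)\longrightarrow H^i_V(Y)\quad\text{is injective for }i\le d,
\end{equation}
because $(1\otimes\theta)\Delta$ is a section of
$B_\bullet\otimes C_\bullet(Y)\to B_\bullet$ in these degrees.

\begin{lemma}\label{L:three}
Let $Y$ be a path-connected $d$-split space and $y_0\in Y$. Let
$f_1,f_2,f_3\colon Y\times Y\to Y'$ be equivariant maps, the two
arguments of $f_j$ being indexed by $\{1,2,3\}\setminus\{j\}$. For
$i\ne j$ let $f_{ji}\colon Y\to Y'$ be obtained from $f_j$ by varying
the argument $i$ and setting the other argument equal to $y_0$.
Suppose that for every $i$ the two maps $f_{ji}$ are homotopic, not
necessarily equivariantly. Then $Y'$ is $(d+1)$-split.
\end{lemma}

\begin{proof}
Extend $\theta$ by zero in degrees above $d$. Then
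$\partial\theta+\theta\partial$ vanishes on $B_{\le d}$, and sends
$p\in B_{d+1}$ to the cycle $o(p)=\theta(\partial p)$. Let
$\Theta\colon B_\bullet\to C_\bullet(Y\times Y)$ be
$(\theta\otimes\theta)\Delta$ followed by the cross product. It is a
chain map on $B_{\le d}$, and for $p=(g_0,\dots,g_{d+1})$ we have
\[
 \Theta(\partial p)=\partial\Theta(p)+o(p)\times\theta(g_{d+1})
 +\theta(g_0)\times o(p).
\]
Since $Y$ is path-connected, this cycle is homologous to
$o(p)\times y_0+y_0\times o(p)$.

Put $\theta'=(f_{1*}+f_{2*}+f_{3*})\Theta$ on $B_{\le d}$. This chain
map preserves the augmentation because $3$ is odd. The cycle
$\theta'(\partial p)$ is homologous to
\[
 \sum_{i=1}^3\ \sum_{j\ne i}(f_{ji})_*\,o(p),
\]
and the two terms of each inner sum cancel in homology. Thus
$\theta'(\partial p)$ is a boundary. As $B_{d+1}$ is free, $\theta'$
extends to it.
\end{proof}

\subsection{Construction of a closed web}

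A colouring cannot turn one word into another. The next lemma says
that, up to degree $d$, this is possible for $2^d$ copies at once.

\begin{lemma}\label{L:convert}
Let $(I,I',I'')$ be a triple and $d\ge0$. There is a web $\Omega_d$
with $2^d$ inputs and $2^d$ outputs such that:

$1^\circ$. it has a colouring when all ends are marked $I'$;

$2^\circ$. when the inputs are marked $I'$ and the outputs are marked
$I$, its variety $Y_d$ is $d$-split.
\end{lemma}

\begin{proof}
Call these two markings {\it idle} and {\it active}. Let $\Omega_0$ be
a single edge. To obtain $\Omega_{d+1}$, take three copies of
$\Omega_d$ and the web $\Pi$ of Lemma~\ref{L:router} with
$\ell=5\cdot2^d$. Glue all inputs of the three copies to outputs of
$\Pi$, and all their outputs to inputs of $\Pi$. There remain
$2^{d+1}$ inputs and $2^{d+1}$ outputs. Property $1^\circ$ is clear.

Give $\Omega_{d+1}$ the active marking. For $j=1,2,3$, make the copy
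$j$ idle and the other two copies active. Then $I$ occurs $2^{d+1}$
times among the inputs of $\Pi$, and equally often among its outputs.
Thus $\Pi$ and the copy $j$ have colourings, and their varieties have
fixed points. Substituting these points in \eqref{E:glue}, we obtain an
equivariant map $f_j\colon Y_d\times Y_d\to Y_{d+1}$.

Let $\Pi_i$ be the web glued from $\Pi$ and the two copies other than
$i$, marked so as to match an active copy $i$. Both maps $f_{ji}$ are
obtained from the gluing map $Y_d\times Y(\Pi_i)\to Y_{d+1}$ by fixing
a point of the second factor. That factor is connected by
Lemma~\ref{L:Y}, so the two maps are homotopic. Lemma~\ref{L:three}
now gives $2^\circ$.
\end{proof}

\begin{lemma}\label{L:closed}
For every $d\ge1$ there is a closed web $\Gamma$ such that $Y(\Gamma)$
is $d$-split, and $\Gamma$ has a sink whose edge is obtained by
successively merging edges labelled $n_1,\dots,n_b$.
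\end{lemma}

\begin{proof}
Let $J=\{1,\dots,b\}$. By Lemma~\ref{L:blocks} there is a relation
\[
 c\,\bigl(J-n\cdot\{1\}\bigr)=\sum_\alpha(I_\alpha-I'_\alpha)
\]
in $\Z^b$, where $c>0$, each pair $I_\alpha,I'_\alpha$ lies in a
triple, and repetitions are allowed. For every $\alpha$ take the
corresponding web of Lemma~\ref{L:convert}, with the active marking.
The outputs of these webs, together with $2^dcn$ copies of the first
block, contain the same blocks as their inputs together with $2^dc$
copies of $J$.

Form one more web. It receives all these outputs and splits them into
single blocks. It also has $2^{d-1}cn$ sources. It merges the blocks
into the required inputs and into $2^dc$ copies of $J$, which end at
sinks. This web has a colouring by construction. Let $\Gamma$ be the
result of gluing everything together. All factors in \eqref{E:glue}
are $d$-split, hence so is $Y(\Gamma)$.
\end{proof}

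\subsection{The symbol}

From now on $\Gamma$ is the web of Lemma~\ref{L:closed} with $d=2^r$.
For a field $L$ we write $H^i(L)$ for its Galois cohomology. The
Stiefel--Whitney classes $w_i(q)\in H^i(L)$ of a quadratic form
$q=\qf{a_1,\dots,a_n}$ are defined by
$\sum w_i(q)=\prod\bigl(1+(a_j)\bigr)$.

\begin{theorem}\label{T:symbol}
There are a field $\kappa\supset\C$ and a quadratic form $q_0$ over
$\kappa$, of rank $n$ and determinant $1$, with $w_r(q_0)\ne0$, such
that the conditions defining $Y(\Gamma)$, written for $q_0$ in place
of the standard form, have a solution
$m_{v,e},\gamma_e\in\Spin(q_0)(\kappa)$.
\end{theorem}

\begin{proof}
Choose a representation of $V$ with an invariant open subset $A$ on
which $V$ acts freely and whose complement has codimension greater
than $d$. The variety $S=(Y(\Gamma)\times A)/V$ is smooth and
connected, and $H^i(S)=H^i_V(Y(\Gamma))$ for $i\le d$. Put
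$\kappa=\C(S)$, and let $q_0$ be the twist of the standard form by the
$V$-torsor $Y(\Gamma)\times A\to S$. The projection to $Y(\Gamma)$ is
equivariant, so it gives the required solution.

The first $n_i-1$ coordinates of the blocks give a basis
$x_1,\dots,x_r$ of $H^1(V)$. Over a field containing $\C$ we have
$(a)^2=0$. Hence the form $\qf{a_1,\dots,a_{k},a_1\cdots a_{k}}$ with
$k$ even has
\begin{equation}\label{E:top}
 w_{k+1}=0,\qquad w_{k}=(a_1)\cdots(a_{k}).
\end{equation}
It follows that $w_r(q_0)$ is the restriction of
$u=x_1\cdots x_r\in H^r(S)$ to the generic point.

Suppose that this restriction is zero. By Voevodsky's theorem
\cite{V1}, motivic cohomology modulo $2$ satisfies
$H^{r,r}(S)=H^r(S)$, and the sequence
\[
 H^{r,r-1}(S)\longrightarrow H^{r,r}(S)\longrightarrow H^r(\kappa)
\]
is exact. So $u$ is the realization of a class $u'\in H^{r,r-1}(S)$.
The Milnor operation $Q_i$ acts on motivic cohomology with bidegree
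$(2^{i+1}-1,2^i-1)$, compatibly with realization \cite{V2,V3}. Thus
$Q_0\cdots Q_{r-2}\,u'$ lies in $H^{2k+1,k}(S)$ with $k=2^{r-1}-1$.
This group is zero because $S$ is smooth.

On the other hand, the topological $Q_i$ are derivations, and
$Q_ix_j=x_j^{2^{i+1}}$. In $H^*(V)=\F_2[x_1,\dots,x_r]$ we therefore
have
\[
 Q_0\cdots Q_{r-2}(x_1\cdots x_r)=
 \sum_{\pi\in S_r}x_{\pi(1)}x_{\pi(2)}^2\cdots x_{\pi(r)}^{2^{r-1}}\ne0.
\]
This class has degree $2^r-1<d$, so by \eqref{E:inj} it is non-zero on
$S$. This is a contradiction.
\end{proof}

\section{Witt data}\label{S:witt}

All fields in the rest of the paper over which we consider forms
contain $\C$. The Witt ring $W(L)$ is then an $\F_2$-algebra, and the
determinant and the classes $w_i$ are defined on it. We write
$\dim\rho$ for the rank of the anisotropic representative of
$\rho\in W(L)$.

We use the following classical facts \cite{EKM,GMS}. By Springer's
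theorem,
\[
 W(\lambda((s)))=W(\lambda)\oplus\qf{s}W(\lambda),\qquad
 \dim(\rho^0+\qf{s}\rho^1)=\dim\rho^0+\dim\rho^1;
\]
the class $\rho^1$ is called the {\it residue}. Likewise
$H^i(\lambda((s)))=H^i(\lambda)\oplus(s)H^{i-1}(\lambda)$. The
residues at the closed points of the affine line give Milnor's exact
sequence
\begin{equation}\label{E:milnor}
 0\to W(\lambda)\to W(\lambda(T))\to
 \bigoplus_{x\in\Aff^1_\lambda}W(\lambda(x))\to0,
\end{equation}
and there is an analogous sequence for $H^i$. A Pfister form whose
symbol is non-zero is anisotropic.

\subsection{Witt data on the graph}

There is $g_0=g_0(n)\ge4$ such that, for every $g\ge g_0$, we can add
edges joining distinct vertices of $\Gamma$ so that it becomes
connected with first Betti number $g$. Fix such a $g$, add the edges
and label them $0$. We keep the notation $\Gamma$ and the names of the
vertices.

A {\it Witt datum} over $L$ consists of classes $q,\rho_e\in W(L)$ of
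determinant $1$, where $e$ runs over the edges. The rank of $q$ is
odd, the rank of $\rho_e$ has the parity of $|e|$, and
\begin{gather}
 \sum_{e\ni v}\rho_e=
 \begin{cases}q&\text{if $v$ is a sink,}\\0&\text{otherwise,}\end{cases}
 \label{E:flow}\\
 \dim\rho_e+\dim(q+\rho_e)\le n.\label{E:bound}
\end{gather}
The datum is called {\it good} if $w_r(q)\ne0$ and, for all $e$,
\begin{equation}\label{E:good}
 \dim\rho_e\le|e|,\qquad \dim(q+\rho_e)\le n-|e|.
\end{equation}
A good datum stays good over every extension in which $w_r(q)$ stays
non-zero. Its edges labelled $0$ have $\rho_e=0$ and do not contribute
to \eqref{E:flow}.

\begin{lemma}\label{L:good}
$1^\circ$. A good datum has $\dim q=n$, and equalities hold in
\eqref{E:good}.

$2^\circ$. A datum which becomes good over an extension is good.

$3^\circ$. A good datum over $\lambda((s))$ comes from a good datum
over $\lambda$.

$4^\circ$. A good datum over $\lambda(T)$ stays good over
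$\lambda((1/T))$.
\end{lemma}

\begin{proof}
$1^\circ$. Apply \eqref{E:flow} at the sink of Lemma~\ref{L:closed}
and at the vertices where its edge is assembled. We find that $q$ is
represented by an orthogonal sum of forms of determinant $1$ and ranks
$n_1,\dots,n_b$; hyperbolic planes are added if necessary. Write these
forms as $\qf{a_{i,1},\dots,a_{i,n_i-1},\prod_ja_{i,j}}$. By
\eqref{E:top}, $w_r(q)$ is the symbol of all the $a_{i,j}$, so the
corresponding Pfister form is anisotropic. The $n$ diagonal entries
are distinct monomials in the $a_{i,j}$, since only one block has size
less than $3$. They give a subform of the Pfister form, and therefore
$\dim q=n$. The equalities follow from
$\dim q\le\dim\rho_e+\dim(q+\rho_e)$.

$2^\circ$. Dimensions do not increase under extension. By $1^\circ$
the original datum has $\dim\rho_e\ge|e|$ and
$\dim(q+\rho_e)\ge n-|e|$. Now \eqref{E:bound} gives \eqref{E:good}.

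$3^\circ$. Let $\nu(\rho)$ be the dimension of the residue of $\rho$.
At a trivalent vertex one class is the sum of the other two, and by
$1^\circ$ the dimensions add up. By Springer's theorem the numbers
$\nu$ add up as well. They do not change at passages. At a source both
classes have dimension $1$ and determinant $1$, so they equal $\qf1$
and have $\nu=0$. Summing the incoming minus the outgoing values of
$\nu$ over all vertices, we get
\[
 (\text{number of sinks})\cdot\nu(q)=0.
\]
Thus $\nu(q)=0$. By $1^\circ$ every $\rho_e$ is a subform of $q$, so
$\nu(\rho_e)=0$ too. All the classes lie in $W(\lambda)$, where they
form a good datum.

$4^\circ$. Consider the completion of $\lambda(T)$ at a closed point.
Either $w_r(q)$ vanishes there, or the datum is good there and comes
from the residue field by $3^\circ$. In both cases $w_r(q)$ has zero
residue. So it comes from a non-zero element of $H^r(\lambda)$, which
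remains non-zero over $\lambda((1/T))$.
\end{proof}

\subsection{Witt data of bundles}

Take a nodal curve over $\overline\Q$ with dual graph $\Gamma$ and
components $D_v\cong\PP^1$. Give every node the structure of a
balanced orbifold point with group $\mu_4$. The result is a twisted
curve in the sense of \cite{AV}. By \cite{Ol} it has an algebraic
versal deformation with smooth base. Near the node $e$ this
deformation is the quotient of $\xi\eta=\tau_e$ by the action
$(\xi,\eta)\mapsto(\zeta\xi,\zeta^{-1}\eta)$ of $\mu_4$, and the
$\tau_e$ are part of a system of local coordinates on the base.

Set these coordinates equal to $c_1t,c_2t,\dots$, where the $c_i\in\C$
are algebraically independent over $\overline\Q$. We obtain a twisted
curve $\mathcal X$ over $\C[[t]]$. Its generic fibre $\Sigma$ is a
smooth curve of genus $g$ over $K=\C((t))$, lying over the generic
point of the moduli space $\mathcal M_{g,\overline\Q}$. The coarse
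model of $\mathcal X$ has the local equation $xy=t^4$ at every node.

For $e\ni v$ choose a local parameter $z$ on $D_v$ at the node $e$. It
defines a $\C((z))$-point of the smooth locus of the special fibre.
Lift it to a $\C((z))[[t]]$-point of $\mathcal X$, and let
$P_{v,e}\in\Sigma\bigl(\C((z))((t))\bigr)$ be the resulting point.

By a {\it Laurent field} we mean an extension $L=\lambda((s))$ of $K$
with $\lambda\supset\C$ and $s^N=t$. Put $L'=\lambda((z))((s))$.
Applying Springer's theorem twice, we get
\begin{equation}\label{E:split}
 W(L')=W(L)\oplus\qf{z}W(L),\qquad \dim(a+\qf zf)=\dim a+\dim f.
\end{equation}
Similarly $H^2(L')=H^2(L)\oplus(z)H^1(L)$.

Let $M^\circ$ be the dense open subset of the moduli space of
$G$-bundles on $\Sigma$ formed by the stable bundles which have only
central automorphisms. The corresponding stack is a $\mu_2$-gerbe over
$M^\circ$, see \cite{BH2}. The centre acts trivially on $\C^n$, so
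there is a universal quadratic bundle $\cQ$ on $M^\circ\times\Sigma$,
of rank $n$ and with trivial determinant. The gerbe of its liftings to
$G$ is pulled back from $M^\circ$. For $p\in M^\circ(L)$ let
$\varphi_{v,e}(p)\in W(L')$ be the class of the fibre of $\cQ$ at
$(p,P_{v,e})$. Since $w_2$ is the obstruction to lifting to $G$, we have
\begin{equation}\label{E:spin}
 \det\varphi_{v,e}(p)=1,\qquad w_2(\varphi_{v,e}(p))\in H^2(L).
\end{equation}

\begin{lemma}\label{L:datum}
For every Laurent field $L$ and every $p\in M^\circ(L)$ there is a
unique Witt datum over $L$ such that, for all $e\ni v$,
\begin{equation}\label{E:datum}
 \varphi_{v,e}(p)=(q+f_e)+\qf zf_e,\qquad\text{where } f_e=\rho_e+|e|\,q.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{E:split}. Over $\C[[s]]$, resolve each
node $xy=s^{4N}$ of the coarse model into a chain of lines with $4N$
nodes $xy=s$. Then extend scalars to $\lambda[[s]]$. The generic fibre
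of $\cQ|_{p\times\Sigma}$ defines a class $\varphi\in W(L(\Sigma))$
which has no residues along the horizontal divisors of this regular
model.

Along a component $D$ of the special fibre, $\varphi$ has an expansion
$\varphi_D=\varphi^0+\qf s\varphi^1$ with $\varphi^i\in W(\lambda(D))$.
At a node of $D$ with a local parameter $z$ defined over $\C$, it
expands further as $a+\qf zf$ with $a,f\in W(L)$. The pair $(a,f)$
does not depend on the choice of $z$. For the component $D_v$ and the
node $e$ this expansion is $\varphi_{v,e}(p)$.

1) We use the reciprocity law which expresses that the Gersten--Witt
sequence is a complex \cite{BW}. Let $x,y$ be regular parameters at a
closed point of the model. If a class has residues near this point
only along $xy=0$, then its iterated residues in the two orders are
equal.

At a smooth point of the special fibre, apply this to $\varphi$ and
$\qf s\varphi$. We see that $\varphi^0$ and $\varphi^1$ have no
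residues there. At a node $xy=s$, apply it to the products of
$\varphi$ with $\qf1$, $\qf x$, $\qf y$ and $\qf{xy}$. We see that the
expansions $a+\qf xf$ and $a'+\qf yf'$ on the two branches have the
same four coefficients in $W(\lambda)$. This means that
\begin{equation}\label{E:node}
 a'=a,\qquad f'=\qf sf.
\end{equation}

2) Choose a coordinate $x$ on $D$ in which the nodes are finite points
$p_i\in\C$, and let $(a_i,f_i)$ be the pairs at these nodes. By
\eqref{E:milnor},
\[
 \varphi_D=q_D+\sum_i\qf{1,x-p_i}f_i\qquad\text{with }q_D\in W(L).
\]
There is no residue at infinity, so $\sum f_i=0$. The differences
$p_i-p_j$ are squares, so $a_i=q_D+f_i$.

In particular, a line of a chain has the same pair at both of its
nodes. A chain has an even number of nodes, so by \eqref{E:node} the
pairs at the two ends of an edge $e$ of $\Gamma$ coincide. Denote this
pair by $(a_e,f_e)$. As $\Gamma$ is connected, $q=a_e+f_e$ does not
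depend on $e$. Define $\rho_e$ by \eqref{E:datum}. The sum of the
labels at a vertex is odd exactly at the sinks, which gives
\eqref{E:flow}. The bound \eqref{E:bound} follows from \eqref{E:split}.

3) By the first relation in \eqref{E:spin}, the rank of $f_e$ is even
and $\det a_e=\det f_e$. Consequently
\[
 w_2(a_e+\qf zf_e)=w_2(a_e+f_e)+(z)\,(\det f_e).
\]
The second relation in \eqref{E:spin} gives $\det f_e=1$. Thus $q$ and
the $\rho_e$ have the required determinants and parities.
\end{proof}

A point $p\in M^\circ(L)$ is called {\it good} if its Witt datum is
good. By \eqref{E:datum}, the datum of a point is compatible with
extensions of Laurent fields.

\section{Irrationality of the moduli space}\label{S:irr}

\subsection{Existence of good points}

\begin{lemma}\label{L:exist}
Let $\kappa$ be the field of Theorem~\ref{T:symbol} and
$L=\kappa((s))$, $s^N=t$. Every non-empty open subset
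$U\subset M^\circ_L$ contains a good $L$-point.
\end{lemma}

\begin{proof}
1) Put $G_0=\Spin(q_0)$. Take the elements $m_{v,e}$, $\gamma_e$ of
Theorem~\ref{T:symbol}. On the edges labelled $0$ put
$m_{v,e}=\gamma_e=1$ and $R_{v,e}=0$.

The elements $m_{v,e}$ at a vertex $v$ lie over commuting involutions.
So they have order dividing $4$ and generate a finite subgroup of
$G_0(\kappa)$. By \eqref{E:vertex} and the Riemann existence theorem,
they are the local monodromies of a Galois cover of $D_v$. This cover
is \'etale over the orbifold component, and it induces a $G_0$-bundle
on that component over $\kappa$. At the node $e$ the generator of
$\mu_4$ acts on the fibre by $m_{v,e}$. The generators determined by
the two branches are mutually inverse. Hence, by \eqref{E:edge}, the
$\gamma_e$ glue these bundles into a $G_0$-bundle on the special fibre
of $\mathcal X_{\kappa[[s]]}$.

The obstructions to deforming it lie in $H^2$ of a coherent sheaf on a
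twisted curve, and so vanish. By the Grothendieck existence theorem
(see \cite{AV}), it extends to a $G_0$-bundle $E$ on
$\mathcal X_{\kappa[[s]]}$.

Consider the quadratic bundle associated with $E$. Its fibre at
$P_{v,e}$ is non-degenerate over $\kappa((z))[[s]]$, hence is
determined by its reduction. The reduction is the twist of $q_0$ by
the extension $\kappa((\sqrt z))$ and the involution under $m_{v,e}$.
This twist multiplies the form on the $(-1)$-eigenspace by $z$. So
the class of the fibre is given by the right-hand side of
\eqref{E:datum}, with
\begin{equation}\label{E:E}
 q=q_0,\qquad \rho_e=q_0|_{R_{v,e}}.
\end{equation}
These classes satisfy \eqref{E:good}, and $w_r(q_0)\ne0$ over $L$.

2) It remains to move $E$ into $U$. The stack of $G_0$-bundles on
$\Sigma_L$ is smooth and geometrically irreducible. Locally it is the
quotient of a variety by a general linear group. Hence there is a
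smooth morphism to this stack from a connected $L$-variety $Z$, with
a point $o\in Z(L)$ representing $E$.

Over $\overline L$, an orientation-preserving isometry between $q_0$
and the standard form identifies $G_0$-bundles with $G$-bundles. Two
such identifications differ by an inner automorphism of $G$, so they
give the same map to the moduli space. For bundles with only central
automorphisms they also give the same identification of the associated
quadratic bundle with $\cQ$. By Galois descent, a dense open subset
$Z^\circ\subset Z$ maps to $U$ over $L$, and the pull-back of $\cQ$ is
the quadratic bundle of the family.

Restrict the quadratic bundle of the family to $Z\times P_{v,e}$ and
diagonalize it near $o$. At all points of $Z(L)$ which are
$s$-adically close to $o$, the diagonal entries differ from their
values at $o$ by squares of $L'$. Since $Z$ is smooth and $L$ is
complete, these points are Zariski dense in $Z$. Choose one of them in
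$Z^\circ$. Its image in $U(L)$ has the datum \eqref{E:E}.
\end{proof}

\subsection{Good points on rational curves}

\begin{lemma}\label{L:line}
Let $L=\lambda((s))$ be a Laurent field, and let
$h\colon\PP^1_L\dashrightarrow M^\circ_L$ be a rational map defined at
$0$ and $\infty$. If $h(0)$ is good, then $h(\infty)$ is good.
\end{lemma}

\begin{proof}
1) Let $T$ be the coordinate on the line. The pull-back of $\cQ$ by
$(h,P_{v,e})$ has a class $\Phi_{v,e}\in W(L'(T))$. We claim that
\begin{equation}\label{E:Phi}
 \Phi_{v,e}=\alpha_{v,e}+\qf z\beta_{v,e}\qquad\text{with }
 \alpha_{v,e},\beta_{v,e}\in W(L(T)).
\end{equation}
Indeed, $\Phi_{v,e}$ has residues only over the closed points $x$ of
$\Aff^1_L$ at which $h$ is not defined. Write
$L(x)=\lambda_x((s_x))$. Then
$L(x)\otimes_LL'=\lambda_x((z))((s_x))$ is a field, and its Witt ring
is $W(L(x))\oplus\qf zW(L(x))$. By \eqref{E:milnor} over $L$, we can
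cancel all the residues by subtracting a class of the form
\eqref{E:Phi}. By \eqref{E:milnor} over $L'$, what remains lies in
$W(L')$, and \eqref{E:split} proves the claim.

Represent all $\alpha_{v,e}$ and $\beta_{v,e}$ by diagonal forms with
entries in $L[T]$. By Lemma~\ref{L:good}, $2^\circ$ and $3^\circ$,
replacing $s$ by one of its roots does not affect whether a point is
good. So we may assume that all non-zero roots of the entries have
integral $s$-adic valuation.

2) For $j\in\Z$ put $T_j=T/s^j$ and $L_j=\lambda(T_j)((s))$. The
inclusion $L(T)\subset L_j$ and the map $h$ give a point
$p_j\in M^\circ(L_j)$. We also have $L'(T)\subset L_j'$, and
$\varphi_{v,e}(p_j)$ is the image of $\Phi_{v,e}$. Thus the classes
$q$ and $f_e$ of $p_j$ are the images in $W(L_j)$ of
$\alpha_{v,e}+\beta_{v,e}$ and $\beta_{v,e}$.

Diagonalize the pull-back of $\cQ$ over the local ring of
$\PP^1_{L'}$ at $0$. For $j\gg0$, every entry differs from its value
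at $0$ by a square of $L'_j$. So the datum of $p_j$ is obtained from
that of $h(0)$ by extension of scalars, and it is good by
Lemma~\ref{L:good}, $3^\circ$. In the same way, for $j\ll0$ the datum
of $p_j$ is obtained from that of $h(\infty)$. By Lemma~\ref{L:good},
$2^\circ$, it suffices to show that if $p_j$ is good, then so is
$p_{j-1}$.

3) Consider the extensions
\[
 L_j\subset\Lambda=\lambda((1/T_j))((s)),\qquad
 L_{j-1}\subset\Lambda'=\lambda((T_{j-1}))((s)).
\]
The Witt rings of $\Lambda$ and $\Lambda'$ are both free over
$W(\lambda)$ with basis $\qf1$, $\qf s$, $\qf T$, $\qf{sT}$.

Take a monic irreducible factor of one of the entries chosen in 1).
Its roots all have the same valuation, which is either at least $j$ or
at most $j-1$. In the first case the factor equals its leading term up
to a square, both in $\Lambda$ and in $\Lambda'$. In the second case
it equals its constant term up to a square in both fields. Therefore
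the datum of $p_j$ over $\Lambda$ and the datum of $p_{j-1}$ over
$\Lambda'$ have the same coordinates in the above basis.

Suppose that $p_j$ is good. Apply Lemma~\ref{L:good}, $3^\circ$,
$4^\circ$ and again $3^\circ$. We find that over $\Lambda$ the datum
of $p_j$ comes from a good datum over $\lambda$. Then over $\Lambda'$
the datum of $p_{j-1}$ comes from the same datum. It is good because
$H^r(\lambda)\to H^r(\Lambda')$ is injective. By Lemma~\ref{L:good},
$2^\circ$, the point $p_{j-1}$ is good.
\end{proof}

\subsection{The main theorem}

We call a complex curve of genus $g$ {\it very general} if its moduli
point lies on no proper closed subvariety of $\mathcal M_g$ defined
over $\overline\Q$.

\begin{theorem}\label{T:main}
Let $n\ge31$ be odd and $g\ge g_0(n)$. Let $M$ be the moduli space of
semistable $\Spin(n)$-bundles on a very general complex curve of genus
$g$. Then, for every dominant rational map $\PP^k\dashrightarrow M$,
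all closed points of the generic fibre have even degree.
\end{theorem}

\begin{proof}
A very general curve and $\Sigma_{\overline K}$ are both obtained from
the geometric generic curve over $\overline\Q$ by an algebraically
closed extension whose transcendence degree is the continuum. So a
suitable isomorphism $\C\cong\overline K$ identifies them, and it is
enough to treat $\Sigma_{\overline K}$.

Suppose that the generic fibre has a point of odd degree. Then there
are non-empty open subsets $U\subset M^\circ$ and $U'\subset\PP^k$, a
morphism $\pi\colon U'\to U$, and a finite \'etale cover $U_1\to U$ of
odd degree which factors through $\pi$. All of these are defined over
a field $\C((s))$ with $s^N=t$. Choose a point $y\in U'(\C((s)))$.

By Lemma~\ref{L:exist} there is a good point $p\in U(\kappa((s)))$. It
lifts to $U_1$, and hence to $U'$, over an extension of odd degree.
Such an extension has the form $\kappa_1((s_1))$ with $s_1^\ell=cs$
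and $c\in\kappa_1$, where $\ell$ and $[\kappa_1:\kappa]$ are odd.
Adjoining a root of an irreducible factor of $X^\ell-c$ of odd degree,
we embed it in a Laurent field $L=\lambda((s^{1/\ell}))$ of odd degree
over $\kappa((s))$. Extensions of odd degree are injective on $H^r$,
so $p$ is still good over $L$.

Join the lift of $p$ to $y$ by a line in $\PP^k_L$, and apply $\pi$.
By Lemma~\ref{L:line} the point $\pi(y)$ is good over $L$. Its class
$q$ therefore has dimension $n$. But this class is defined over
$\C((s))$, where every anisotropic form has rank at most $2$. This is
a contradiction.
\end{proof}

\begin{corollary}
Under the same assumptions, $M$ is not retract rational, and hence is
neither stably rational nor rational. Every generically finite
dominant rational map from a projective space to $M$ has even degree.
The phase space $T^*M^\circ$ of the Hitchin system is not stably
rational.
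\end{corollary}

\begin{proof}
A rational section is a point of degree one in the generic fibre. The
generic fibre of a generically finite map is a single point whose
degree is the degree of the map. Finally, $T^*M^\circ$ is birational
to the product of $M$ and an affine space.
\end{proof}

\end{document}
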